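\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{main}[thm]{Main Theorem}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{d\mu}
\newcommand{\eps}{\varepsilon}
\newcommand{\ric}{\mathrm{Ric}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\title[Prescribed scalar curvature and volume form]{The prescribed scalar curvature problem for metrics with a given volume form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a closed manifold of dimension at least three with positive Yamabe invariant, the scalar curvature and the volume form of a metric can be prescribed arbitrarily and simultaneously. We deduce this from an $h$-principle that holds for every sign of the Yamabe invariant. It also shows that the non-Einstein unit volume metrics of any given constant scalar curvature $r\ge0$ form a space weakly equivalent to the space of all metrics of positive scalar curvature.
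\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a closed connected manifold of dimension $m\ge3$. By a theorem of Kazdan and Warner~\cite{KW}, as soon as $X$ carries one metric of positive scalar curvature, all smooth functions on $X$ are scalar curvatures. The hypothesis is equivalent to the positivity of the Yamabe invariant
\[
 \sigma(X)=\sup_C Y(C),\qquad Y(C)=\inf_{g\in C}\frac{\int_X R_g\,\dv_g}{\vol(X,g)^{1-2/m}}.
\]
Here $C$ runs over the conformal classes, $R_g=R(g)$ is the scalar curvature, and $\dv_g$ is the volume form.

Kobayashi~\cite{Ko} added the requirement that the total volume be $1$. He treated all cases except constants $\ge\sigma(X)>0$. Matsuo~\cite{Ma} obtained those from the gluing theorem of Corvino, Eichmair and Miao~\cite{CEM}. For manifolds with boundary, see~\cite{CS}.

\begin{thm}[\cite{Ko,Ma}]\label{thm:KM}
If $\sigma(X)>0$, then for each $f\in C^\infty(X)$ there is a metric $g$ with $R_g=f$ and $\vol(X,g)=1$.
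\end{thm}

We strengthen this in two ways: we prescribe the volume at every point, and we describe the topology of the set of solutions. Volume forms are understood as smooth positive densities, so $X$ need not be orientable. Spaces of metrics carry the $C^\infty$ topology. For $f\in C^\infty(X)$ and a volume form $\omega$, put
\[
 \Z(f,\omega)=\{g: R_g=f,\ \dv_g=\omega\},\qquad
 \U(f,\omega)=\{g: R_g>f,\ \dv_g\le\omega\}.
\]
We call $(f,\omega)$ \emph{realisable} if $\Z(f,\omega)\neq\emptyset$. For constant $f$, Moser's theorem~\cite{Mo} reduces this to the problem of Kobayashi. For other $f$ it does not, since a diffeomorphism that corrects the volume form also moves the scalar curvature.

We call a metric \emph{critical} if there is a function $u\ge0$, not identically zero, such that $\nabla^2u-u\,\ric$ is pure trace. A metric of constant scalar curvature is critical exactly when it is Einstein (Lemma~\ref{lem:critical}). Let $\Z^*(f,\omega)$ be the set of non-critical metrics in $\Z(f,\omega)$.

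\begin{main}\label{thm:main}
Let $X$ be any closed connected manifold of dimension $\ge3$. For every $f\in C^\infty(X)$ and every volume form $\omega$, the spaces $\Z^*(f,\omega)$ and $\U(f,\omega)$ are weakly homotopy equivalent. In particular, $(f,\omega)$ is realisable whenever some metric satisfies $R_g>f$ and $\dv_g\le\omega$.
\end{main}

A small multiple of a metric of positive scalar curvature satisfies both inequalities. This gives our first improvement of Theorem~\ref{thm:KM}.

\begin{cor}\label{cor:all}
If $\sigma(X)>0$, then for every $f\in C^\infty(X)$ and every volume form $\omega$ there is a metric $g$ with $R_g=f$ and $\dv_g=\omega$.
\end{cor}

The second concerns the space $\M^+(X)$ of metrics of positive scalar curvature.

\begin{cor}\label{cor:homotopy}
If $f\ge0$, then $\Z^*(f,\omega)$ is weakly homotopy equivalent to $\M^+(X)$. For each constant $r\ge0$, so is the space of non-Einstein metrics with scalar curvature $r$ and total volume $1$. For $f>0$ and $r>0$, the equivalences are the inclusions.
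\end{cor}

Thus every path component of $\M^+(X)$ contains a unit volume metric of each constant scalar curvature $r>0$. On $S^7$ these metrics have infinitely many path components, by~\cite{Ca}. On an orientable $3$-manifold with $\sigma>0$ the non-Einstein ones form a weakly contractible space, by~\cite{BK}.

The Einstein metrics have to be removed. By \cite[Corollary B]{Yu}, a metric $C^2$-close to a round metric, with the same scalar curvature and volume, is round. So for $X=S^m$ and $r=\sigma(S^m)$ the round metrics are open and closed in the full solution space. By Corollary~\ref{cor:homotopy}, the inclusion of that space in $\M^+(S^m)$ is then not injective on $\pi_0$.

Lohkamp~\cite{Lo} showed that a $C^0$-small change of metric can lower the scalar curvature by any positive function, up to a small error. Aliouane, Rifford and Theilli\`ere~\cite{ART} reproved this with corrugations. Recently Wan~\cite{Wa} removed the error for constant target functions by a conformal change. On closed manifolds, our method removes it for all target functions and keeps the volume form.

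\begin{cor}\label{cor:closure}
A smooth metric $g$ is a uniform limit of metrics in $\Z(f,\omega)$ if and only if $R_g\ge f$ and $\dv_g=\omega$.
\end{cor}

For the other signs of $\sigma(X)$ we have the following, where $f_-=\max(-f,0)$.

\begin{thm}\label{thm:nonpositive}
Assume that $\sigma(X)\le0$.
\begin{enumerate}
\item If $\int_Af\,\omega<\sigma(X)\,\omega(A)^{1-2/m}$ for some measurable $A\subset X$, then $(f,\omega)$ is realisable.
\item If $\|f_-\|_{L^{m/2}(\omega)}\le|\sigma(X)|$, then $(f,\omega)$ is realisable if and only if $f\equiv\sigma(X)\,\omega(X)^{-2/m}$ and $\sigma(X)=Y(C)$ for some $C$.
\end{enumerate}
In particular, if $\sigma(X)=0$, then $(f,\omega)$ is realisable if and only if either $f$ is negative somewhere, or $f\equiv0$ and $X$ has a scalar-flat metric.
\end{thm}

The realisable pairs are therefore completely determined when $\sigma(X)\ge0$. When $\sigma(X)<0$, it is natural to guess that $\|f_-\|_{L^{m/2}(\omega)}>|\sigma(X)|$ implies realisability. This is false.

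\begin{thm}\label{thm:hyperbolic}
Let $X$ be a closed orientable hyperbolic $3$-manifold. Suppose that $f$ is not constant and $\|f_-\|_{L^{3/2}(\omega)}=|\sigma(X)|$. Then $(f,c\,\omega)$ is not realisable for any $c>1$ sufficiently close to $1$.
\end{thm}

For $\sigma(X)<0$ we do not have an explicit numerical criterion that closes the gap between the two parts of Theorem~\ref{thm:nonpositive}.

\section{Proof}

\subsection{Outline}
We turn the two inequalities defining $\U(f,\omega)$ into equalities one at a time, and in families. The missing volume is supplied by many small conformal bubbles, which are then spread out by a $C^0$-small diffeomorphism. The excess scalar curvature is removed by trace-free waves of high frequency, followed by an elliptic correction.

The linearised equation for this correction may have a cokernel. In \cite{Ma} the analogous difficulty is avoided by choosing metrics that are not $V$-static. We must work with a given family, so we instead solve for the cokernel by adjusting the amplitude of the waves.

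Below, $K$ is a compact metric space, and a \emph{family} is a map on $K$ that is continuous for the $C^\infty$ topology. We write $\M_\omega=\{g:\dv_g=\omega\}$ and $\Delta=\tr\nabla^2$.

\subsection{Critical metrics}
Let $g\in\M_\omega$ and let $h$ be a $g$-trace-free symmetric tensor, regarded also as an endomorphism. Then $ge^h:=g(e^h\cdot,\cdot)$ lies in $\M_\omega$. The linearisation of $R|_{\M_\omega}$ and its formal adjoint are
\[
 L_gh=\Div\Div h-\langle\ric,h\rangle,\qquad L_g^*u=(\nabla^2u-u\,\ric)^\circ,
\]
where $\circ$ denotes the trace-free part. The equation $L_g^*u=0$ is known as the static perfect fluid equation. As in Fischer and Marsden~\cite{FM}, we use the fact that $L_gL_g^*$ is elliptic. Its principal part is $\frac{m-1}{m}\Delta^2$.

\begin{lemma}\label{lem:critical}
Let $g$ be a metric on $X$.
\begin{enumerate}
\item If $R_g$ is constant, then $g$ is critical if and only if it is Einstein.
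\item Let $b\ge0$ be smooth. If $b\not\equiv0$ or $g$ is not critical, then $b+L_gh>0$ for some smooth trace-free $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
The divergence of $L_g^*u=0$ reads
\[
 (m-1)\,d\Delta u=-R_g\,du+\tfrac{m-2}{2}\,u\,dR_g.
\]
Together with $\nabla^2u=u\,\ric^\circ+\frac1m(\Delta u)g$, this is a linear system of ordinary differential equations for $(u,du,\Delta u)$ along any curve. Hence a non-trivial $u\in\ker L_g^*$ is non-zero on a dense set.

(1) For an Einstein metric take $u=1$. Conversely, if $R_g$ is constant and $L_g^*u=0$, then $\int u|\ric^\circ|^2=\int\langle\nabla^2u,\ric^\circ\rangle=0$. If $u\ge0$ is non-trivial, it follows that $\ric^\circ=0$.

(2) Suppose that the affine space $b+\operatorname{im}L_g$ misses the open cone of positive functions in $C^0(X)$. The Hahn--Banach theorem gives a non-zero measure $u\ge0$ with $L_g^*u=0$ and $\int bu\le0$. By ellipticity $u$ is smooth, so $g$ is critical. Since $u>0$ on a dense set, $b\equiv0$.
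\end{proof}

\subsection{Lowering the scalar curvature}
The next statement is the main step. It makes no non-degeneracy assumption on the metrics $g_s$.

\begin{prop}\label{prop:lower}
Let $g_s\in\M_\omega$ and $b_s>0$, $s\in K$, be families of metrics and of functions. There is a family $g_{s,t}\in\M_\omega$, $(s,t)\in K\times[0,1]$, such that
\[
 g_{s,0}=g_s,\qquad R(g_{s,t})=R(g_s)-t\,b_s,
\]
and $\ker L^*_{g_{s,t}}=0$ for $t>0$. Moreover, $\sup_{s,t}\|g_{s,t}-g_s\|_{C^0}$ can be made arbitrarily small.
\end{prop}

We first define the waves. Each of them is the leading term of a corrugation of the kind used in \cite{ART,Wa}. Fix finitely many charts $(x_j^1,\dots,x_j^m)$ and functions $\chi_j$ compactly supported in them with $\sum\chi_j^2=1$. Let $\xi_j$ be a positive constant multiple of $x_j^1$. We let these constants grow so fast that $d\xi_i\pm d\xi_j\ne0$ on $\supp\chi_i\cap\supp\chi_j$ for $i\neq j$. By a \emph{phase} we mean $\xi_j$ or $2\xi_j$, with domain $\supp\chi_j$, or $\xi_i\pm\xi_j$ for $i\ne j$, with domain $\supp\chi_i\cap\supp\chi_j$. No phase has a critical point in its domain.

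Given a metric $g$, let $e_j^1,\dots,e_j^m$ be the Gram--Schmidt orthonormalisation of $dx_j^1,\dots,dx_j^m$. For a function $a$ and a real number $k\ge1$, set
\[
 A_j(g)=\frac{2}{|d\xi_j|_g}\,(e_j^2\otimes e_j^2-e_j^3\otimes e_j^3),\qquad
 H_k(g,a)=\frac ak\sum_j\chi_j\sin(k\xi_j)A_j(g).
\]
Then $A_j$ is trace-free, $A_j(\nabla\xi_j,\cdot)=0$, and $|A_j|^2|d\xi_j|^2=8$.

\begin{lemma}\label{lem:wave}
For $\tau\in\R$ we have
\[
 R\bigl(ge^{\tau H_k(g,a)}\bigr)=R_g-\tau^2a^2+\sum_{\theta}c_\theta\cos(k\theta)+k^{-1}r_k,
\]
where $\theta$ runs over the phases and the coefficients are as follows.
\begin{enumerate}
\item $c_\theta$ is a smooth function of $x$, $\tau$ and the $1$-jets of $g$ and $a$. It is independent of $k$, and vanishes if $\tau=0$ or if $x$ is outside the domain of $\theta$.
\item $r_k$ is a smooth function of $x$, $\tau$ and the $2$-jets of $g$ and $a$, affine in the second derivatives of $g$. It is locally bounded uniformly in $k$, as are all its derivatives in the variables other than $x$.
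\end{enumerate}
\end{lemma}

\begin{proof}
Put $h=\tau H_k(g,a)$ and $\gamma=ge^h$. Let $\Gamma$ be the difference between the connection of $\gamma$ and the connection $\nabla$ of $g$. The volume forms agree, so $\Gamma^p_{pj}=0$ and $\gamma^{ij}\Gamma^p_{ij}=-\nabla_j\gamma^{jp}$. The formula for the change of the Ricci tensor then gives
\begin{equation}\label{eq:scal}
 R_\gamma=\gamma^{ij}\ric(g)_{ij}-\nabla_i\nabla_j\gamma^{ij}+\gamma^{ij}\Gamma^p_{iq}\Gamma^q_{jp}.
\end{equation}
Note that $\nabla^lh=O(k^{l-1})$. The first term of \eqref{eq:scal} is $R_g+O(k^{-1})$.

The second term is $\Div\Div h-\frac12\Div\Div(h^2)+O(k^{-1})$. Since $A_j(\nabla\xi_j,\cdot)=0$,
\[
 \Div\Div h=\tau\sum_j\cos(k\xi_j)\,\langle d\xi_j,\Div(a\chi_jA_j)\rangle+O(k^{-1}).
\]
The tensor $k^2h^2$ is a combination of the functions $\cos k(\xi_i\pm\xi_j)$. Its non-oscillating part contributes $O(k^{-2})$ to $\Div\Div(h^2)$. The rest contributes terms $c_\theta\cos(k\theta)+O(k^{-1})$.

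Up to $O(k^{-1})$, the third term of \eqref{eq:scal} is a quadratic form evaluated on the leading part $\tau a\sum_j\chi_j\cos(k\xi_j)\,d\xi_j\otimes A_j$ of $\nabla h$. The cross terms have the phases $\xi_i\pm\xi_j$. The value of the form on $d\xi_j\otimes A_j$ is $-\frac14|d\xi_j|^2|A_j|^2=-2$. So the diagonal terms add up to
\[
 -2\tau^2a^2\sum_j\chi_j^2\cos^2(k\xi_j)=-\tau^2a^2-\tau^2a^2\sum_j\chi_j^2\cos(2k\xi_j).
\]

Each error above is $k^{-1}$ times a smooth function of $k^{-1}\in[0,1]$, of the $\sin(k\xi_j)$ and $\cos(k\xi_j)$, and of $x$, $\tau$ and the $2$-jets. It is affine in the second derivatives of $g$, because $h$ depends on $g$ pointwise. This gives (2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Fix $p>m$. We often omit $s$ from the notation. All bounds and limits are uniform in $s$.

\emph{Step 1: splitting the equation.}
There is a finite-dimensional space $E\subset C^\infty(X)$, with $L^2(\omega)$-orthogonal projection $\Pi$, such that
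\[
 L_{g_s}L_{g_s}^*+\Pi\colon W^{4,p}\to L^p
\]
is invertible for all $s$. Indeed, this operator has index zero and kernel $E^\perp\cap\ker L_{g_s}^*$. So $E=\ker L^*_{g_{s_0}}$ works for $s$ near $s_0$, and a finite sum of such spaces works on $K$.

Let $G$ be the inverse, and put $P=L_g^*G$ and $S=\Pi G$. Then
\[
 L_gP=I-S.
\]
The operator $P\colon L^p\to W^{2,p}$ depends continuously on $s$, and it is compact as a map into $C^1$. The components of $S$ are integrals against families of smooth functions.

Let $B\subset E$ be a closed ball about $0$, of radius $\delta\le1$, with $b_s+z>0$ for all $z\in B$ and $s\in K$. For $\phi\in L^p$ and $y=(\tau,z)\in[-1,1]\times B$, define
\[
 w=P\phi,\qquad \tilde g=ge^w,\qquad a=\sqrt{b+z},\qquad \gamma=\tilde ge^{\tau H_k(\tilde g,a)}.
\]
The metric $\gamma$ is of class $W^{2,p}$ and has volume form $\omega$. Lemma~\ref{lem:wave}, applied to $\tilde g$, gives
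\begin{equation}\label{eq:split}
 R_\gamma=R_g-\tau^2b+F_k(\phi,y)-(S\phi+\tau^2z),
\end{equation}
where
\[
 F_k(\phi,y)=\phi+Q(w)+\sum_\theta c_\theta(\tilde g,a,\tau)\cos(k\theta)+k^{-1}r_k(\tilde g,a,\tau)
\]
and $Q(w)=R(ge^w)-R_g-L_gw$. We can write
\[
 Q(w)=Q_2(x,w)\nabla^2w+Q_1(x,w,\nabla w),
\]
where $Q_2(x,0)=0$ and $Q_1$ vanishes to second order at $(w,\nabla w)=0$. Second derivatives of $w$ enter $F_k$ affinely, and $W^{2,p}\subset C^1$. So $F_k$ is a smooth map into $L^p$, and each of its derivatives is bounded on bounded sets, uniformly in $k$. We will solve first $F_k=0$ and then $S\phi+\tau^2z=0$.

\emph{Step 2: the equation $F_k=0$.}
Say that a quantity is \emph{weakly null} if it is bounded in $L^p$ and tends weakly to $0$ as $k\to\infty$, uniformly in $s$ and $y$. The phases have no critical points, so
\[
 \phi^0_k=-\sum_\theta c_\theta(g,a,\tau)\cos(k\theta)
\]
is weakly null. Hence $w_k^0=P\phi_k^0$ tends to $0$ in $C^1$, and $\nabla^2w_k^0$ is weakly null. It follows that $F_k(\phi_k^0,y)\to0$ in $L^p$. It also follows that, in operator norm,
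\[
 D_\phi F_k(\phi_k^0,y)=I+M_k+o(1),\qquad M_k\psi=n_k\cdot(P\psi,\nabla P\psi),
\]
with a weakly null coefficient $n_k$. Namely, $n_k$ consists of $\partial_wQ_2(x,0)\nabla^2w_k^0$ and of the derivatives of the $c_\theta$ in $(w,\nabla w)$ at $0$, multiplied by $\cos(k\theta)$.

The operators $M_k$ are uniformly bounded on $L^p$. We claim that $\|M_k^2\|\to0$. Take any sequence with $k\to\infty$, with $(s,y)$ convergent, and with $\psi_k$ bounded in $L^p$. Along a subsequence $P\psi_k$ converges in $C^1$, so $M_k\psi_k$ tends weakly to $0$. Then $PM_k\psi_k\to0$ in $C^1$, so $M_k^2\psi_k\to0$ in $L^p$. This proves the claim. Therefore
\[
 (I+M_k)^{-1}=(I-M_k)(I-M_k^2)^{-1}
\]
exists and is uniformly bounded for large $k$.

The second derivatives of $F_k$ are uniformly bounded, so the inverse function theorem applies on a ball of fixed radius about $\phi_k^0$. For $k\ge k_0$ it gives a unique zero $\phi_k(y)$ of $F_k(\cdot,y)$ in that ball. Moreover, $\|\phi_k-\phi_k^0\|_{L^p}\to0$, and $D_\phi F_k$ has a uniformly bounded inverse at $\phi_k$. The zero is smooth in $y$, and it and its $y$-derivatives are continuous in $(k,s,y)$. By implicit differentiation, each $y$-derivative is bounded uniformly in $k$. At $\tau=0$ we have $\phi_k^0=0$, $F_k(0,y)=0$ and $D_\phi F_k(0,y)=I$. Thus
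\begin{equation}\label{eq:tau0}
 \phi_k(0,z)=0,\qquad \partial_\tau\phi_k(0,z)=-L_gH_k(g,\sqrt{b+z}).
\end{equation}

\emph{Step 3: the equation $S\phi_k+\tau^2z=0$.}
The maps $Z_k=S\phi_k\colon[-1,1]\times B\to E$ tend uniformly to $0$, since $\phi_k$ is weakly null. They are bounded in $C^4$, so they tend to $0$ in $C^3$. By \eqref{eq:tau0} and Taylor's formula,
\begin{equation}\label{eq:taylor}
 -\tau^{-2}Z_k(\tau,z)=\tau^{-1}SL_gH_k(g,\sqrt{b+z})-\int_0^1(1-\lambda)(\partial_\tau^2Z_k)(\lambda\tau,z)\,d\lambda.
\end{equation}
Increase $k_0$ so that the integral has $C^1(B)$ norm at most $\delta/4$.

Let $\eta(k)$ be the supremum over $s$ of the $C^1(B)$ norm of $z\mapsto SL_gH_k(g,\sqrt{b+z})$. After integration by parts, the components of this map and of its derivative are sums of integrals of $\chi_j\sin(k\xi_j)$ against functions bounded in $C^\infty$. By non-stationary phase, $\eta(k)=O(k^{-l})$ for every $l$. The function
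\[
 \bar\eta(k)=e^{-k}+4\delta^{-1}\sup_{k'\ge k}\eta(k')
\]
is continuous and strictly decreasing, and it too is $O(k^{-l})$ for every $l$. For $\tau\in(0,1]$, let $k(\tau)$ be the least $k\ge k_0$ with $\bar\eta(k)\le\tau$. This is continuous in $\tau$. For small $\tau$ we have $\tau=\bar\eta(k(\tau))$, so
\begin{equation}\label{eq:slow}
 \tau\,k(\tau)^l\to0\quad\text{as }\tau\to0,\text{ for every }l.
\end{equation}

With $k=k(\tau)$, the map \eqref{eq:taylor} has $C^1(B)$ norm at most $\delta/2$. It is therefore a contraction of $B$ into its interior. Its fixed point $z$ depends continuously on $(s,\tau)$. Let $g_{s,\tau^2}$ be the metric $\gamma$ given by this $z$ and by $\phi=\phi_{k(\tau)}(\tau,z)$, and put $g_{s,0}=g_s$.

By \eqref{eq:split}, $R(g_{s,t})=R(g_s)-tb_s$. Both $w$ and $H_k$ tend to $0$ in $C^0$ as $k\to\infty$. So $g_{s,t}-g_s$ is uniformly small if $k_0$ is large.

\emph{Step 4: smoothness and continuity.}
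Put $v=G\phi\in W^{4,p}$, so that $w=L_g^*v$. The metric $\gamma$ is a pointwise function of $g$, $w$ and the smooth functions
\[
 \alpha_j=\tau k^{-1}a\chi_j\sin(k\xi_j),\qquad k=k(\tau).
\]
By \eqref{eq:slow}, the $\alpha_j$ are bounded in every $C^l$, uniformly on $K\times(0,1]$, and they tend to $0$ in $C^\infty$ as $\tau\to0$.

The equation $R_\gamma=R_g-\tau^2b$ thus takes the form
\[
 \mathcal A(x,v,\nabla v,\nabla^2v)\cdot\nabla^4v=\mathcal B(x,v,\dots,\nabla^3v),
\]
where $\mathcal A$ and $\mathcal B$ are locally bounded in $C^\infty$, uniformly in $(s,\tau)$. For large $k_0$, both $w$ and the $\alpha_j$ are $C^0$-small. The principal part is then close to $\frac{m-1}m\Delta^2$, so the equation is uniformly elliptic.

The function $v$ is bounded in $W^{4,p}\subset C^{3,1-m/p}$. Schauder theory now shows that $v$ is smooth and uniformly bounded in every $C^l$. It depends continuously on $(s,\tau)$ in $W^{4,p}$, and $\|v\|_{W^{4,p}}=O(\tau)$ by Step 2. By interpolation, $v$ is continuous in $C^\infty$ on $K\times[0,1]$, with value $0$ at $\tau=0$. Hence $g_{s,t}$ is a family on $K\times[0,1]$.

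\emph{Step 5: injectivity of $L_\gamma^*$.}
Fix $\tau>0$. At our solution, both $D_\phi F_k$ and $\tau^2I+D_zZ_k$ are invertible. So the derivative of $(\phi,z)\mapsto(F_k,S\phi+\tau^2z)$ is an automorphism of $L^p\times E$. By \eqref{eq:split}, the derivative of $(\phi,z)\mapsto R_\gamma$ is onto $L^p$. It factors through $L_\gamma$, because $\gamma$ always has volume form $\omega$. Hence $\ker L_\gamma^*=0$.
\end{proof}

\subsection{Raising the volume form}
The idea of gaining volume by attaching many spheres appears in \cite{Ko,CEM,Ma}. We need only an inequality for the scalar curvature, so we can use small multiples of the Aubin--Talenti functions. These can be switched on continuously.

\begin{prop}\label{prop:raise}
Let $g_s$ and $\beta_s\ge0$, $s\in K$, be families of metrics and of smooth densities, and let $\eps>0$. There is a family of metrics $g_s'$ such that
\[
 \dv_{g_s'}=\dv_{g_s}+\beta_s,\qquad R(g_s')\ge R(g_s)-2\eps,
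\]
and $g_s'=g_s$ whenever $\beta_s\equiv0$.
\end{prop}

Put $q=\frac{m+2}{m-2}$ and $\kappa=\frac{4(m-1)}{m-2}$. Recall that $u^{4/(m-2)}g$ has volume form $u^{q+1}\dv_g$ and scalar curvature $u^{-q}(R_gu-\kappa\Delta u)$.

\begin{lemma}\label{lem:bubble}
Let $O\subset X$ be open and non-empty, and let $M,V,\eps>0$. There is a family of functions $v_s\ge0$, supported in a fixed compact subset of $O$, with
\[
 -\kappa\Delta_{g_s}v_s\ge Mv_s^q-\eps/2,\qquad\int_Xv_s^{q+1}\,\dv_{g_s}\ge V.
\]
\end{lemma}

\begin{proof}
Let $r$ be the $g_s$-distance from a point, and let $U_\lambda=(\lambda/(\lambda^2+r^2))^{(m-2)/2}$. We have $\Delta r=(m-1)/r+O(r)$ and $r|\partial_rU_\lambda|\le(m-2)U_\lambda$. So, on a ball of fixed radius,
\[
 -\Delta U_\lambda\ge m(m-2)U_\lambda^q-CU_\lambda,
\]
with $C$ independent of $s$, $\lambda$ and the centre. Choose $M'$ with $\kappa Ct\le\eps/2+M't^q$ for all $t\ge0$. Then choose $\delta>0$ with $\kappa m(m-2)\delta^{1-q}\ge M+M'$. The function $\delta U_\lambda$ satisfies the required differential inequality on the ball.

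Multiply it by a fixed cut-off function equal to $1$ near the centre. Away from the centre, $U_\lambda\to0$ in $C^2$ as $\lambda\to0$. So the product satisfies the inequality on all of $X$ for small $\lambda$. The integral of its $(q+1)$-st power tends, uniformly in $s$, to $\delta^{q+1}\int_{\R^m}(1+|x|^2)^{-m}dx$. This limit depends on neither the centre nor the cut-off. Let $v_s$ be the sum of sufficiently many such functions with disjoint supports in $O$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:raise}]
Fix a reference metric. For small $\rho$, cover $X$ by the balls $B_j$ of radius $2\rho$ about a maximal $\rho$-separated set. Each ball meets a bounded number of the others. So the balls can be sorted into $n_0$ classes of pairwise disjoint balls, with $n_0$ independent of $\rho$. Choose $\rho$ so that each $R(g_s)$ varies by at most $\eps$ over distances up to $4n_0\rho$. Let $\{\zeta_j\}$ be a partition of unity subordinate to the cover.

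Choose $M$ such that
\[
 \sup_{s,x}|R(g_s)|\,\bigl((1+t)^q-(1+t)\bigr)\le\eps/2+Mt^q\qquad(t\ge0).
\]
Take pairwise disjoint non-empty open sets $O_j\subset B_j$. Let $v_{j,s}$ be given by Lemma~\ref{lem:bubble} for $O_j$, with $V>\max_s\int\beta_s$. There is a unique $\theta_j(s)\in[0,1]$ for which the density
\[
 \nu_{j,s}=\bigl((1+\theta_j(s)v_{j,s})^{q+1}-1\bigr)\dv_{g_s}
\]
has the same integral as $\zeta_j\beta_s$. By strict monotonicity, $\theta_j$ is continuous.

Put $u=1+\sum_j\theta_jv_{j,s}$ and $\hat g_s=u^{4/(m-2)}g_s$. Since $\theta_j^q\le\theta_j\le1$, we have $-\kappa\Delta u\ge M(u-1)^q-\eps/2$. By the choice of $M$,
\[
 R(\hat g_s)\ge R(g_s)-\eps,\qquad \dv_{\hat g_s}=\dv_{g_s}+\sum_j\nu_{j,s}.
\]

Now replace $\nu_{j,s}$ by $\zeta_j\beta_s$, one class of balls at a time. All the intermediate densities are positive. Each difference $\zeta_j\beta_s-\nu_{j,s}$ has integral zero and is supported in a fixed compact subset of $B_j$. By the Poincar\'e lemma it has a compactly supported primitive in $B_j$, depending linearly and continuously on it. Moser's method~\cite{Mo} therefore realises each of the $n_0$ steps by a family of diffeomorphisms supported in disjoint balls.

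The composite $\Phi_s$ moves points by at most $4n_0\rho$, and it is the identity if $\beta_s\equiv0$. The metrics $g_s'=\Phi_s^*\hat g_s$ have the required properties.
\end{proof}

\subsection{The space of solutions}
An inclusion $\mathcal X\subset\mathcal Y$ is a weak homotopy equivalence if every map $(D,\partial D)\to(\mathcal Y,\mathcal X)$ from a disc of dimension $\ge0$ can be deformed, as a map of pairs, into $\mathcal X$.

\begin{proof}[Proof of Main Theorem~\ref{thm:main}]
We omit $(f,\omega)$ from the notation. Put
\[
 \V=\{g\in\M_\omega:R_g>f\},\qquad
 \N=\Z^*\cup\{g\in\M_\omega:R_g\ge f,\ R_g\not\equiv f\}.
\]
We show that each inclusion in $\Z^*\subset\N\supset\V\subset\U$ is a weak homotopy equivalence.

First let $g_s$ be a map $(D,\partial D)\to(\U,\V)$. Apply Proposition~\ref{prop:raise} on $D\times[0,1]$, with $\beta_{s,t}=t(\omega-\dv_{g_s})$ and $2\eps<\min(R(g_s)-f)$. This gives a homotopy in $\U$ that is stationary on $\partial D$ and ends in $\V$.

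Next let $g_s$ be any map $D\to\N$. By Lemma~\ref{lem:critical}, for each $s$ there is a trace-free $h_s$ with $R(g_s)-f+L_{g_s}h_s>0$. The trace-free part of the same tensor works for nearby parameters, and the condition is convex in $h_s$. So a partition of unity on $D$ makes $h_s$ a family. Put $g_s^\eps=g_se^{\eps h_s}$. Then
\[
 R(g_s^\eps)-f=(1-\eps)\bigl(R(g_s)-f\bigr)+\eps\,c_{s,\eps},
\]
where $c_{s,\eps}$ is a family of functions with $c_{s,0}=R(g_s)-f+L_{g_s}h_s$. Choose $\eps_0\in(0,1]$ so that $c_{s,\eps}>0$ for $0\le\eps\le\eps_0$. Then $g_s^\eps\in\V$ for $0<\eps\le\eps_0$. This settles the inclusion $\V\subset\N$.

Finally, suppose in addition that $g_s\in\Z^*$ for $s\in\partial D$. The set
\[
 K=(D\times\{\eps_0\})\cup(\partial D\times[0,\eps_0])
\]
is a disc with boundary $\partial D\times\{0\}$. The map $(s,\eps)\mapsto g_s^\eps$ on $K$ is homotopic in $\N$ to the given map, relative to the boundary. The functions $b_{s,\eps}=(R(g_s^\eps)-f)/\eps$ equal $c_{s,\eps}$ when $s\in\partial D$. Hence they extend to a positive family on all of $K$.

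Apply Proposition~\ref{prop:lower} to $g_s^\eps$ and $b_{s,\eps}$, and evaluate the result at $t=\lambda\eps$ for $\lambda\in[0,1]$. This homotopy is stationary where $\eps=0$. Where $\eps>0$, it lies in $\V$ for $\lambda<1$ and in $\Z^*$ for $\lambda=1$. This settles the inclusion $\Z^*\subset\N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:homotopy}]
If $f\ge0$, then $\U\subset\M^+(X)$. Multiplication by a constant in $(0,1]$ preserves $\U$, and a small constant moves any given compact subset of $\M^+(X)$ into $\U$. So this inclusion is a weak equivalence. If $f>0$, then also $\N\subset\M^+(X)$. The inclusions of $\V$, hence of $\N$, hence of $\Z^*$, in $\M^+(X)$ are then weak equivalences.

Now let $\omega(X)=1$. For a unit volume metric $g$, Moser's method gives an isotopy that pulls $\dv_g$ back to $\omega$. It depends continuously on $g$ and is trivial if $\dv_g=\omega$. By Lemma~\ref{lem:critical}, the non-Einstein unit volume metrics with scalar curvature $r$ therefore deformation retract onto $\Z^*(r,\omega)$.
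\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:closure}]
Gromov~\cite{Gr} and Bamler~\cite{Ba} proved that a continuous lower bound for the scalar curvature passes to smooth $C^0$-limits. So the conditions are necessary.

Conversely, a metric $g$ satisfying them lies in $\Z$ or in $\N$. In the second case it is the smooth limit of the metrics $g^\eps\in\V$ constructed above. Apply Proposition~\ref{prop:lower} to $g^\eps$, with $b=R(g^\eps)-f$ and $t=1$.
\end{proof}

\subsection{Non-positive Yamabe invariant}
Like Kazdan and Warner, we now move $f$ by diffeomorphisms. Ours have controlled volume distortion, and they make $f$ close to a constant only in a weak sense.

\begin{proof}[Proof of Theorem~\ref{thm:nonpositive}]
(1) It suffices to find an element of $\U(f,\omega)$. Approximate $A$ in measure by finitely many disjoint small open balls $O_l$. Put $V=\sum\omega(O_l)$, $\lambda_l=\omega(O_l)/V$ and $f_l=\sup_{O_l}f$. If the approximation is good enough, then
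\[
 \bar f:=\sum_l\lambda_lf_l<\sigma(X)V^{-2/m}.
\]
Rescaling a suitable Yamabe metric, we obtain a metric $g$ of constant scalar curvature $R_g>\bar f$, and a number $\Lambda>1$, with $\Lambda\vol(X,g)<V$.

For $i\ge2$, triangulate $X$ with mesh less than $1/i$. Inside each $m$-simplex $T$, choose disjoint smooth closed balls $D_{T,l}$ of $g$-volume $(1-1/i)\lambda_l\vol(T,g)$. Since $\Lambda\lambda_l\vol(X,g)<\omega(O_l)$, there are disjoint smooth closed balls $D'_{T,l}\subset O_l$ with $\omega(D'_{T,l})=\Lambda\vol(D_{T,l},g)$. The disc theorem gives a diffeomorphism $\Phi_i$ of $X$ taking each $D_{T,l}$ onto $D'_{T,l}$.

Let $\nu\ge\Lambda\dv_g$ be a volume form of total mass $\omega(X)$ that equals $\Lambda\dv_g$ on the balls $D_{T,l}$. Then $\nu-\Phi_i^*\omega$ has integral zero over $X$ and over each ball. So it has a primitive whose pull-back to each sphere $\partial D_{T,l}$ vanishes. The corresponding Moser flow preserves the balls. Composing with it, we may assume that $\Phi_i^*\omega=\nu$.

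We have $f\circ\Phi_i\le f_l$ on $D_{T,l}$. Hence there are uniformly bounded smooth functions $\psi_i\ge f\circ\Phi_i$ that converge weakly to $\bar f$. Let $\bar\psi_i$ be the $g$-mean of $\psi_i$, and solve
\[
 -\kappa\Delta_gu_i=\psi_i-\bar\psi_i
\]
with $u_i$ of mean $1$. The Green operator is compact from $L^p$ to $C^0$ for $p>m$, so $u_i\to1$ uniformly. For large $i$, the metric $g_i=u_i^{4/(m-2)}g$ therefore satisfies
\[
 R(g_i)=\psi_i+R_g-\bar f+o(1)>f\circ\Phi_i,\qquad \dv_{g_i}\le\Lambda\dv_g\le\Phi_i^*\omega.
\]
So $(\Phi_i^{-1})^*g_i\in\U(f,\omega)$.

(2) Let $g\in\Z(f,\omega)$, and let $u^{4/(m-2)}g$ be a unit volume Yamabe metric. By H\"older's inequality,
\[
 \sigma(X)\ge Y([g])=\int_X(\kappa|\nabla u|^2+fu^2)\,\omega\ge\kappa\int_X|\nabla u|^2\,\omega-\|f_-\|_{L^{m/2}(\omega)}.
\]
The hypothesis forces $u$ to be constant and $Y([g])=\sigma(X)$. So $f$ is the stated constant. Conversely, if $Y(C)=\sigma(X)$, rescale a Yamabe metric in $C$ and apply Moser's theorem.
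\end{proof}

\subsection{Hyperbolic three-manifolds}
Let $\|W\|$ be the simplicial volume of a closed orientable $3$-manifold $W$, normalised to equal the volume when $W$ is hyperbolic. Perelman's work implies that every metric on $W$ with $R\ge-6$ has volume at least $\|W\|$; see \cite[\S3]{AST}. Apply this to Yamabe metrics, and use the H\"older inequality above. We find that every metric $g$ on $W$ satisfies
\begin{equation}\label{eq:perelman}
 \int_W(R_g)_-^{3/2}\,\dv_g\ge6^{3/2}\|W\|.
\end{equation}
From now on $X$ is orientable and hyperbolic, of volume $V_0$. Then $\sigma(X)=-6V_0^{2/3}$.

The next lemma says that a metric of almost minimal volume has no thin neck. The doubling in its proof follows Agol, Storm and Thurston~\cite{AST}. For the stability of the volume bound, compare~\cite{KSX}.

\begin{lemma}\label{lem:neck}
For each $c>0$ there is $\eps>0$ with the following property. Let $g$ be a metric on $X$ with $R_g=-6$ and volume at most $V_0+\eps$. If a smooth domain and its complement both have volume at least $c$, then their common boundary has area greater than $\eps^2$.
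\end{lemma}

\begin{proof}
Let $\eps$ be small, and suppose that a domain of volume $v$ violates the statement. Among sets of finite perimeter, let $\Omega$ minimise
\[
 J(\Omega)=|\partial\Omega|+\eps(\vol\Omega-v)^2.
\]
Then $|\partial\Omega|\le\eps^2$ and $|\vol\Omega-v|\le\sqrt\eps$. The set $\Omega$ is isoperimetric, so $\partial\Omega$ is a non-empty smooth embedded surface. Its mean curvature $H=-2\eps(\vol\Omega-v)$ satisfies $|H|\le\eps$.

Move one component $\Sigma$ of $\partial\Omega$ along its unit normal $n$. The second variation of $J$ and the Gauss equation give
\[
 0\le-\int_\Sigma\bigl(|\mathrm{II}|^2+\ric(n,n)\bigr)+2\eps|\Sigma|^2\le2\pi\chi(\Sigma)+3|\Sigma|+2\eps|\Sigma|^2.
\]
For small $\eps$, the orientable surface $\Sigma$ is therefore a sphere or a torus.

The manifold $X$ is aspherical, and the abelian subgroups of $\pi_1(X)$ are trivial or infinite cyclic. So each inclusion $\Sigma\to X$ extends to a map from a ball or a solid torus. Cut $X$ along $\partial\Omega$, and attach a copy of this filling to each of the two copies of each $\Sigma$. We obtain closed oriented manifolds with maps to $X$. The degrees add up to $1$, because the fillings cancel in pairs. Hence there is a piece $N$ whose filled manifold $\bar N$ satisfies $\|\bar N\|\ge V_0$.

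Simplicial volume is additive under connected sums and along incompressible tori, and it does not increase under Dehn filling; see \cite{So} and \cite[Chapter 6]{Th}. Applied to the prime factors of $N$, these facts show that the double $DN$ satisfies
\begin{equation}\label{eq:double}
 \|DN\|\ge2\|\bar N\|\ge2V_0.
\end{equation}
On the other hand, $N$ is a component of $\Omega$ or of its complement. So $\vol N\le V_0-c/2$.

Let $u$ be a smooth function on $N$, and let $N_t=\{u^2>t\}$. Comparing $\Omega$ with $\Omega\setminus N_t$ or with $\Omega\cup N_t$, we get, for almost every $t$,
\[
 |N_t\cap\partial N|\le|\{u^2=t\}|+2\eps\vol(X,g)\vol N_t.
\]
Integration in $t$ gives $\int_{\partial N}u^2\le\int_N(|\nabla u|^2+2u^2)$. With $H$ taken for the outer normal of $N$, it follows that
\[
 \int_N(8|\nabla u|^2-6u^2)+2\int_{\partial N}Hu^2\ge-(6+4\eps)\int_Nu^2.
\]
Let $u>0$ be the first eigenfunction of this quadratic form, and let $\lambda\ge-(6+4\eps)$ be its eigenvalue. The metric $u^4g$ on $N$ has minimal boundary and scalar curvature $\lambda u^{-4}$. So its integral of $R_-^{3/2}$ is at most $(6+4\eps)^{3/2}\vol N$.

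By \cite[Proposition 3.1]{Mi}, as stated in \cite[\S4]{AST}, the doubled metric is a uniform limit of smooth metrics. These agree with it outside shrinking collars, and their scalar curvatures are uniformly bounded below. Now \eqref{eq:perelman} and \eqref{eq:double} give
\[
 6^{3/2}V_0\le(6+4\eps)^{3/2}(V_0-c/2),
\]
which is false for small $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyperbolic}]
Suppose that $(f,c_i\omega)$ is realisable for a sequence $c_i\to1$. Write a realising metric as $e^{2\psi_i}g_i$ with $R(g_i)=-6$, and let $V_i\ge V_0$ be the volume of $g_i$. Put
\[
 F_i=f_-e^{2\psi_i}/6,\qquad \nu=(f_-/6)^{3/2}\omega.
\]
Then $\nu(X)=V_0$ and $F_i^{3/2}\dv_{g_i}=c_i\nu$. Integrate the identity $-fe^{2\psi_i}=6+4\Delta\psi_i+2|\nabla\psi_i|^2$ and use H\"older's inequality. This gives
\[
 V_i+\frac13\int_X|\nabla\psi_i|^2\,\dv_{g_i}\le\int_XF_i\,\dv_{g_i}\le(c_iV_0)^{2/3}V_i^{1/3}.
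\]
Consequently
\[
 V_i\to V_0,\qquad\int_X|\nabla\psi_i|^2\,\dv_{g_i}\to0,\qquad\int_X\Bigl(F_i^{3/2}-\tfrac32F_i+\tfrac12\Bigr)\dv_{g_i}\to0.
\]

The last integrand is non-negative, vanishes only where $F_i=1$, and grows like $F_i^{3/2}$. So $\int|F_i^{3/2}-1|\,\dv_{g_i}\to0$. It follows that $\dv_{g_i}\to\nu$ in total variation, and that $\psi_i\to-\frac12\log(f_-/6)$ in $\nu$-measure.

The function $f$ is not constant and is negative somewhere. Since $X$ is connected, $f$ is not constant on $\{f<0\}$. So there are $t_1<t_2$ and $c>0$ such that $\{\psi_i<t_1\}$ and $\{\psi_i>t_2\}$ both have $g_i$-volume at least $c$ for large $i$. By the coarea formula, there are regular level sets of $\psi_i$, at levels in $(t_1,t_2)$, whose areas tend to $0$. This contradicts Lemma~\ref{lem:neck}.
\end{proof}

\end{document}
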